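\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bfR}{\mathbb R}
\newcommand{\bfC}{\mathbb C}
\newcommand{\bfZ}{\mathbb Z}
\newcommand{\bfH}{\mathbb H}
\newcommand{\mass}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Two-Ended Constant Mean Curvature Surfaces in Hyperbolic Space and Vortex Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The catenoid is the only complete minimal surface in Euclidean 3-space with finite total curvature and two embedded ends. Rossman and Sato showed that the analogous statement for constant mean curvature 1 surfaces in hyperbolic 3-space fails in genus 1. We determine what takes its place, in every genus $g\ge1$, for the surfaces whose total curvature is close to its infimum $4\pi(g+1)$.

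Every such surface has a plane of symmetry that exchanges its ends. It consists of two horospheres joined by $g+1$ asymptotically equal catenoidal necks, and the necks are arranged as a rigidly rotating equilibrium of $g+1$ identical point vortices. Conversely, each nondegenerate equilibrium comes from exactly one family of surfaces. In this range there is therefore exactly one family of genus 1, and there are exactly two of genus 2. No symmetry is assumed and no computer is used.
\end{abstract}

\section{Introduction}

Our starting point is Schoen's theorem \cite{S} that a complete connected minimal immersion in $\bfR^3$ with finite total curvature and two embedded ends is a catenoid. By Lawson's correspondence, the hyperbolic counterparts of minimal surfaces are the surfaces of constant mean curvature (CMC) 1 in $\bfH^3$. We call a complete connected CMC 1 surface of genus $g$, with finite total curvature and exactly two ends, both embedded, a {\em catenoid cousin of genus $g$}.

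Catenoid cousins of genus 0 are classified \cite{B}, \cite{UY1}. Levitt and Rosenberg \cite{LR} proved that a properly embedded CMC surface with at most two points at infinity is a punctured sphere of revolution, so a catenoid cousin of positive genus must intersect itself. Rossman and Sato \cite{RS} gave a computer-assisted proof that genus 1 examples exist, and Fujimori and Rossman \cite{FR} found numerical examples up to genus 20. Both papers begin by imposing enough symmetry to leave a single period. The question behind them is which catenoid cousins there are. Even the tori are listed as unclassified in \cite{RUY}.

We answer this question near the least possible total curvature. Use coordinates $(Z,h)\in\bfC\times\bfR^+$ on the upper half-space. An end that converges to $\infty$ is a graph $h\sim C|Z|^{1-\mu}$. For $g\ge1$ the two ends have the same exponent $\mu>1$, and the total absolute curvature is $4\pi(g+\mu)$ (section 2). Throughout the paper we put
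\[ n=g+1\; ,\qquad \tau=\frac{\mu^2-1}{4n}\; . \]
A {\em vortex crystal} is an $n$-tuple $v$ of distinct complex numbers such that
\begin{equation}\label{crystal}
\bar v_j=\sum_{l\ne j}\frac{2}{v_j-v_l}\; ,\qquad j=1,\dots,n\; .
\end{equation}
These are the rigidly rotating configurations of $n$ identical point vortices \cite{A}. They are also the critical points of the Coulomb energy
\[ \mathcal E(v)=\sum_j|v_j|^2-4\sum_{j<l}\log|v_j-v_l|\; . \]
Two configurations are {\em equivalent} if they differ by $O(2)$ and a relabeling. A crystal is {\em nondegenerate} if the Hessian of $\mathcal E$ has only the rotational kernel $\bfR\, iv$. We write $\Sym(v)$ for the subgroup of $O(2)$ that preserves the set $\{v_j\}$.

\begin{theorem}\label{t1}
For each $g\ge1$ there is a $\mu_g>1$ such that every catenoid cousin of genus $g$ with $\mu<\mu_g$ is invariant under reflection in a totally geodesic plane that exchanges its ends. The fixed set of this reflection on the surface consists of $n$ closed curves, which we call the waists.

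Place the ends at $0$ and $\infty$ and the plane at the unit hemisphere. Choose a point $(Z_j,h_j)$ on each waist, and call $\tau^{-1/2}(Z_1,\dots,Z_n)$ the neck configuration. Then every sequence with $\mu\to1$ has a subsequence along which
\begin{itemize}
\item the neck configurations converge to a vortex crystal;
\item near each waist, the surfaces magnified by $1/\tau$ converge to a catenoid of waist radius $2$;
\item away from $(0,1)$, the surfaces converge to the two horospheres through $(0,1)$ centered at $0$ and $\infty$.
\end{itemize}
\end{theorem}

The choice of points on the waists affects the neck configuration only by $O(\sqrt\tau)$. The second theorem is the converse of the first.

\begin{theorem}\label{t2}
Let $v$ be a nondegenerate vortex crystal with $n\ge2$ points, and let $\delta>0$ be small. For every $\mu>1$ sufficiently close to $1$ there is, up to congruence, exactly one catenoid cousin of genus $n-1$ and exponent $\mu$ whose neck configuration is within $\delta$ of a configuration equivalent to $v$. Its symmetry group is isomorphic to $\bfZ_2\times\Sym(v)$.
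\end{theorem}

\begin{corollary}\label{cor}
Suppose there are finitely many inequivalent crystals with $g+1$ points, all nondegenerate. Then for each $\mu>1$ close to $1$, the congruence classes of catenoid cousins of genus $g$ and exponent $\mu$ correspond bijectively to these crystals. In particular, for such $\mu$ there is exactly one catenoid cousin of genus $1$, and there are exactly two of genus $2$.
\end{corollary}

Schoen's proof produces a plane of symmetry exchanging the ends, and then planes of symmetry through the axis. Theorem \ref{t1} says that near $\mu=1$ the first plane survives in $\bfH^3$. Theorem \ref{t2} says that the others survive only as far as the crystal has them. Aref and Vainchtein \cite{AV} found crystals without any symmetry numerically. Any nondegenerate such crystal gives a catenoid cousin with a single nontrivial symmetry. The collinear crystal is nondegenerate for every $n$ (section 4), so the theorems have content in every genus, and the infimum of the total curvature is indeed $4\pi(g+1)$.

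The existence part belongs to a known circle of gluing constructions. Pacard and Pimentel \cite{PP} and Traizet \cite{T} join tangent horospheres by one neck at each point of tangency, and we adapt Traizet's method of opening nodes. Pacard and Rosenberg \cite{PR} attach handles to nodoids in $\bfR^3$ by placing several necks on a small regular polygon, which is the simplest crystal. Our main task is to show that there are no other surfaces. Two features of the argument may be useful elsewhere:
\begin{itemize}
\item A monotonicity formula of Li--Yau type \cite{LY} shows that every blow-up is a catenoid, and a count of the critical points of a Busemann function shows that the catenoids carry all the topology. A similar picture of two spheres and $g+1$ catenoids was found by Scharrer, Schlierf and West \cite{SSW} for degenerating closed surfaces with Willmore energy near $8\pi$. We do not use their result.
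\item Nothing is assumed about the relative sizes, signs or distances of the necks. All of these are determined by examining the pair of necks that interacts most strongly.
\end{itemize}

We obtain no explicit value for $\mu_g$ and no classification for larger $\mu$. Near a degenerate crystal we reduce the problem to a $C^1$-small perturbation of (\ref{crystal}), but we do not solve it.

Section 2 collects background, and section 3 finds the necks. Section 4 explains informally why crystals appear and gives examples. Sections 5--7 set up the period problem, estimate its solutions, and prove the theorems.

\section{The Weierstrass representation}

We view $\bfH^3$ as the positive Hermitian $2\times2$ matrices of determinant 1. The point $(Z,h)$ is
\[ X=\frac1h\begin{pmatrix}h^2+|Z|^2&Z\\ \bar Z&1\end{pmatrix} , \]
so $o=(0,1)$ is the identity matrix $I$. Let $E_{12},E_{21}$ be matrix units, let $E_0=\operatorname{diag}(1,-1)$, and let $\sigma=E_{12}+E_{21}$. Reflection in the unit hemisphere is $X\mapsto\sigma\bar X\sigma$. For $s\in\bfC^2$ put
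\[ \Pi(s)=\begin{pmatrix}-s_1s_2&s_1^2\\-s_2^2&s_1s_2\end{pmatrix}\; ,\qquad\text{so that}\quad \Pi(\sigma s)=-\sigma\Pi(s)\sigma\; . \]
We write $\nu$ for the unit normal in the direction of the mean curvature vector, and $1\pm\kappa$, with $\kappa\ge0$, for the principal curvatures. The Gaussian curvature is $-\kappa^2$. The next two lemmas combine results of \cite{B}, \cite{UY1}, \cite{UY2}, \cite{ST} and \cite{CHR}; see also \cite{RUY}, and \cite{BPS} for the spinor form.

\begin{lemma}
Let $A$ be a nowhere vanishing holomorphic matrix $1$-form on a Riemann surface $M$, locally of the form $\Pi(s)dz$. Every $\bfH^3$-valued solution of
\[ dX=AX+XA^* \]
is a conformal CMC $1$ immersion of the universal cover of $M$, and $X=FF^*$ with $dF=AF$. Every CMC $1$ surface arises in this way. The hyperbolic Gauss map $G=s_1/s_2$ is the endpoint of the geodesic ray in the direction $\nu$.
\end{lemma}

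\begin{lemma}\label{ends}
Let $\Sigma$ be compact of genus $g$, and let $X$ be single valued on $M=\Sigma\setminus\{p,q\}$. Then $X$ is a catenoid cousin if and only if $A$ has poles of order exactly two at $p$ and $q$. In that case $\deg G=g+1$, and the ends converge to $G(p)$ and $G(q)$. If $G(p)=\infty$ and $z$ is a coordinate with $z(p)=\infty$, then
\[ \Res_pA_{22}=\tfrac14(1-\mu_p^2)\; ,\qquad h\asymp|z|^{1-\mu_p}\; ,\qquad X_{11}\asymp|z|^{1+\mu_p} \]
for some $\mu_p>0$. The total absolute curvature is $2\pi(2g+\mu_p+\mu_q)$.
\end{lemma}

Whether or not $X$ is single valued, the first row of $F$ has exponents $(1\pm\mu_p)/2$ in $z$ at such a pole, where $\mu_p$ is defined by the residue. So the monodromy there has trace $-2\cos\pi\mu_p$.

We will use the following examples:
\begin{itemize}
\item $A=E_{12}dz$ gives the horosphere $(z,1)$. Also, $A=E_{21}dw$ gives its mirror image in the unit hemisphere.
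\item If $X\to I$ and $A/r\to\hat A$ with $r\to0$, then the surfaces magnified by $1/r$ converge to the minimal surface $\int(\hat A+\hat A^*)$. Its Gauss map is $G$.
\item This minimal surface is a catenoid with vertical axis when $\hat A_{12}=\rho\,dG$ with $\rho$ real and nonzero. The waist radius is $2|\rho|$.
\end{itemize}

For $y\in\bfH^3$ let $d$ be the distance to $y$. Put $V=\cosh d$, and let $V_\nu$ be its normal derivative.

\begin{lemma}\label{mass}
On a catenoid cousin, the measure $\mass_y=\Delta\log(V-1)\,d\mathrm{Area}$ equals
\[ \Big(1+\frac{V_\nu}{V-1}\Big)^2d\mathrm{Area}+4\pi\sum_{X(x)=y}\delta_x\; , \]
and its total mass is $2\pi(2+\mu_p+\mu_q)$. If the density vanishes on an open subset of a CMC $1$ surface, that subset lies in horospheres through $y$.
\end{lemma}

\begin{proof}
On the surface, $\Delta V=2(V+V_\nu)$ and $|\nabla V|^2=V^2-1-V_\nu^2$. This gives the density. The atoms come from $\log(V-1)=2\log d+O(1)$, and the total mass comes from $V\asymp|z|^{1+\mu_p}$ at $p$ and its analogue at $q$. If $V+V_\nu\equiv1$, differentiation shows that the traceless shape operator annihilates $\nabla V$. So the surface is umbilic, and its equation shows that it extends through $y$.
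\end{proof}

We record three limiting cases.
\begin{itemize}
\item The density is $(1+\coth(d/2)\,d_\nu)^2$. If $y$ tends to infinity, the limiting density again vanishes only on horospheres.
\item A horosphere has total mass $4\pi$ for every $y$.
\item Under magnification $\mass_y$ becomes $\Delta\log|x-y|^2$. On a minimal surface its density vanishes identically only for a plane through $y$. On a complete minimal surface of finite total curvature, the total mass is $4\pi$ times the sum of the multiplicities of the ends.
\end{itemize}
Mass is lower semicontinuous under smooth convergence of pieces of surfaces.

\begin{lemma}\label{double}
A catenoid cousin of genus $g\ge1$ has a double point. Moreover $G(p)\ne G(q)$ and $\mu_p=\mu_q>1$.
\end{lemma}

\begin{proof}
There is a double point by \cite{LR}. Centering Lemma \ref{mass} at it gives $\mu_p+\mu_q>2$. If $G(p)=G(q)=\infty$, the residue theorem for $A_{22}$ gives $\mu_p^2+\mu_q^2=2$, a contradiction. So we may take $G(p)=\infty$ and $G(q)=0$. Then $\Res_qA_{22}=(\mu_q^2-1)/4$, and the residue theorem gives $\mu_p=\mu_q$.
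\end{proof}

\section{Catenoidal Necks}

Let $M_k$ be catenoid cousins of genus $g\ge1$ with $\mu_k\to1$. We pass to subsequences freely and usually omit $k$. Every $\mass_y$ has total mass $8\pi+o(1)$. A {\em neck} is a sequence of annuli in $M_k$ that, magnified by factors tending to infinity, converge smoothly to a complete catenoid. We let the annuli exhaust the catenoid slowly enough that they stay uniformly close to it, at each scale, up to and beyond their boundary circles.

\begin{proposition}\label{necks}
After applying isometries we have $G(p)=\infty$ and $G(q)=0$, and there are $n$ disjoint necks $C_1,\dots,C_n$ with vertical axes that converge to $o$. Their complement in $\Sigma$ has two components $\Omega^+\ni p$ and $\Omega^-\ni q$. Both are planar and adjacent to every neck. Uniformly, $G\to\infty$ on $\Omega^+$ and $G\to0$ on $\Omega^-$. Away from $o$, the surfaces converge to the horospheres through $o$ centered at $0$ and $\infty$.
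\end{proposition}

\begin{proof}
{\em Step 1: Every nonplanar blow-up is a neck.} First suppose that the magnified surfaces have bounded curvature on intrinsic balls of each fixed radius about a base point, and that the limit is not flat. The limit is a complete minimal surface of finite total curvature whose ends have total multiplicity at most 2. It has no double point, since the atoms there would use all the mass. So it has no end of multiplicity 2, and by \cite{S} it is a catenoid. The usual choice of points of almost maximal curvature now gives the following: if $r_k\le1$ and $r_k\kappa(x_k)\to\infty$, there is a neck of scale $o(r_k)$ within distance $r_k$ of $x_k$.

Next suppose only that some pieces, magnified by $1/r_k\to\infty$, converge to a nonplanar minimal surface. If the curvature bound failed, there would be a much smaller neck at distance $O(r_k)$. Let $y$ be its center. Then $\mass_y$ gives mass $8\pi-o(1)$ to that neck and a definite additional mass to the nonplanar piece, which is impossible. So the piece is part of a neck.

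\smallskip
{\em Step 2: There is a neck.} Put a generic point $\xi$ of the sphere at infinity at $\infty$. Then $-\log h$ is a proper Morse function on $M$, bounded below. At the $n$ critical points where $\nu$ points up, $G=\xi$ and the Hessian has eigenvalues $\pm\kappa$. Where $\nu$ points down, the eigenvalues are $2\pm\kappa$. Let $N_0$ be the number of minima and $N_1$ the number of saddles with $\nu$ pointing down. Then $N_0-n-N_1=\chi(M)=-2g$, so
\begin{equation}\label{morse}
N_1=N_0+g-1\; .
\end{equation}
Since $N_0\ge1$, there is a point $x_k$ with $\kappa>2$.

If $y$ is a double point, the absolutely continuous part of $\mass_y$ has mass $4\pi(\mu-1)\to0$. If $\kappa$ were uniformly bounded, the surfaces near $x_k$ would therefore converge to a horosphere, contradicting $\kappa(x_k)>2$. So there is a neck. Move its center to $o$.

\smallskip
{\em Step 3: The Gauss map near a neck.} Each neck carries total curvature nearly $4\pi$. Hence $\kappa$ is locally bounded in $\bfH^3$ outside a finite set $\mathcal P$. The measure $\mass_o$ concentrates on our neck, so every local limit outside $\mathcal P$ is part of a horosphere through $o$. By continuation, that whole horosphere minus $\mathcal P$ is in the limit. Each such horosphere uses mass $4\pi$ of $\mass_y$ for generic $y$, so at most two occur.

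Choose $t$ so that $B_{2t}(o)\cap\mathcal P=\{o\}$, and let $U$ be the part of $M$ in $B_t(o)$. Let $\mathcal B$ be the finite set consisting of the centers of the limit horospheres and the limits of $G(p)$, $G(q)$ and the branch values of $G$. Take a closed disc disjoint from $\mathcal B$, with a Möbius coordinate $u$. On it $G$ has $n$ inverse branches. A branch that meets $U$ converges uniformly to $o$, because $G$ approaches $\mathcal B$ on $\{\delta\le d\le t\}$ for each $\delta>0$.

On such a branch we may write $A=\Pi(u,1)\,\omega(u)du$ with $\omega\ne0$. We claim that $\omega'/\omega$ is locally bounded. If it is not, rescale $u$ at points where $|\omega'/\omega|$ times the distance to the boundary of a smaller disc is largest. The rescaled logarithmic derivatives converge to a nonzero bounded entire function, hence to a constant $\lambda$. The magnified surfaces then converge to the real part of $e^{\lambda u}$ times a null vector. This covers a punctured plane infinitely often, contradicting the mass bound.

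So $\omega$, divided by a constant, converges to a nonvanishing function. The magnified branch converges to a minimal surface with Gauss map $u$, and by Step 1 it lies in a neck. The Gauss map of a catenoid is injective, so different branches lie in different necks.

Call these necks $C_1,\dots,C_{n'}$, and add their limit normals to $\mathcal B$. Choosing the disc to avoid the limit normals of our original neck, we have $1\le n'\le n$. Every value outside a fixed small neighborhood of $\mathcal B$ is taken $n'$ times in $U$, and once on each neck. Thus $G$ approaches $\mathcal B$ uniformly on $U\setminus\bigcup C_j$, and it is nearly constant on each component.

\smallskip
{\em Step 4: The two horospheres.} Let $\Omega$ be a component of $U\setminus\bigcup C_j$ adjacent to a neck, and put the limit of $G|_\Omega$ at $\infty$. The normal is nearly vertical on $\Omega$, so $\Re Z$ has no critical point there. Nor can $\Re Z$ attain its maximum on the boundary of a neck, since the catenoid continues outward. Therefore $\Omega$ reaches $\partial B_t(o)$.

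The two sides of a neck have opposite normals. So the limit consists of two horospheres tangent at $o$, with opposite normals. We rotate their centers to $\infty$ and $0$.

\smallskip
{\em Step 5: There are $n$ necks.} Suppose there is a neck at distance at least $\delta$ from $o$. Steps 3 and 4, applied to it, give two tangent horospherical pieces with opposite normals. The density of $\mass_o$ cannot tend to zero on both of them, because $d_\nu$ has opposite signs at the point of tangency. This contradicts the concentration of $\mass_o$. Hence $\kappa$ is bounded outside each ball about $o$, and then it tends to zero there.

Apply (\ref{morse}) with $\xi$ and its antipode, seen from $o$, outside $\mathcal B$. Each limit horosphere contributes a minimum, so $N_1\ge n$. These $N_1$ saddles have $\kappa>2$, so they converge to $o$, and at them $G$ tends to the antipode of $\xi$. They therefore lie in compact parts of the necks. There the endpoint of the ray in the direction $-\nu$ converges in $C^1$ to the injective Gauss map of a catenoid. So each neck contains at most one of these saddles, and $n'=n$.

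\smallskip
{\em Step 6: The complement.} The necks now account for the whole degree of $G$. So on each component $\Omega$ of $\Sigma\setminus\bigcup C_j$, the map $G$ tends uniformly to $\infty$ or to $0$. Each $\Omega$ contains an end. Otherwise the subharmonic function $V$ would confine it to a small ball about $o$, contrary to Step 4.

Suppose $G\to\infty$ on $\Omega$. Then $A_{12}$ has no zeros on $\Omega$ and has a double pole at each end in $\Omega$. Near each boundary circle it has the winding of $dG$ on the exterior of a round disc. Cap the boundary circles to get a closed surface of genus $\gamma$. Then $2\gamma-2=-2\cdot\#\{\text{ends in }\Omega\}$, so $\gamma=0$ and $\Omega$ contains one end. The case $G\to0$ is the same. Thus there are two components, and every neck joins them. Isometries tending to the identity make $G(p)=\infty$ and $G(q)=0$ exactly.
\end{proof}

\section{Vortex Crystals}

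We first give a heuristic reason for (\ref{crystal}), which is not used in the proofs. Near $o$ the two horospheres are $h=1$ and $h\approx1-|Z|^2$. Necks of waist radius $2\tau$ at the points $Z_j$ add logarithmic terms to both sheets, and the difference of the heights becomes approximately
\[ \text{const}-|Z|^2+4\tau\sum_j\log|Z-Z_j|\; . \]
A catenoid has parallel ends. So after the $j$th logarithm is removed, this function should be critical at $Z_j$. That is (\ref{crystal}) for $Z_j=\sqrt\tau\,v_j$. For two planes in $\bfR^3$ the term $|Z|^2$ is missing, and the resulting equations have no solution, in agreement with Schoen's theorem.

We now turn to examples. Summing (\ref{crystal}) gives $\sum v_j=0$. The linearization of (\ref{crystal}) is
\[ \bar f+Lf=0\; ,\qquad (Lf)_j=\sum_{l\ne j}\frac{2(f_j-f_l)}{(v_j-v_l)^2}\; . \]
The following facts are classical \cite{A}.

\begin{lemma}\label{examples}
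For each $n\ge2$ there is one collinear crystal up to equivalence, and it is nondegenerate. It is the only crystal for $n=2$. For $n=3$ the only other crystal is an equilateral triangle, which is also nondegenerate.
\end{lemma}

\begin{proof}
On ordered real configurations, $\mathcal E$ is proper and strictly convex, so it has one critical point. There (\ref{crystal}) gives $L(v^m)=mv^m+$ lower powers of $v$. So $L$ is real with eigenvalues $0,1,\dots,n-1$. The equations $(L+1)\Re f=0$ and $(L-1)\Im f=0$ then have a one-dimensional solution space.

For $n=3$, equation (\ref{crystal}) and $\sum v_j=0$ give
\[ \sum_{l\ne j}(v_j-v_l)\Big(\frac2{|v_j-v_l|^2}-\frac13\Big)=0\; . \]
So a noncollinear crystal is equilateral. For it, $L1=0$, $Lv=\bar v$ and $L\bar v=0$. Writing $f$ in the basis $1,v,\bar v$ shows that the kernel is $\bfR\,iv$.
\end{proof}

\section{Period Problem for the Genus $g$ Catenoid Cousin}

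Take $a_j,b_j\in\bfC$ and $\eps_j\in\bfC\setminus\{0\}$, for $j=1,\dots,n$, such that
\[ \Phi=\max_{j\ne l}\Big\{\frac{|\eps_l|}{|a_j-a_l|},\ \frac{|\eps_l|}{|b_j-b_l|}\Big\} \]
is small. Let $\Sigma^+$ be the $z$-sphere minus the discs $|z-a_j|<|\eps_j|$, and let $\Sigma^-$ be the $w$-sphere minus the discs $|w-b_j|<|\eps_j|$. Glue them along their boundaries by
\begin{equation}\label{glue}
(z-a_j)(w-b_j)=\eps_j^2\; .
\end{equation}
This gives a surface $\Sigma$ of genus $n-1$, with marked points $p$ at $z=\infty$ and $q$ at $w=\infty$. We call the gluing circles {\em seams}. Let $x_j^*$ be the point $z=a_j+\eps_j$, $w=b_j+\eps_j$ of the $j$th seam. Put
\[ \alpha_j=\sum_{l\ne j}\frac{\eps_l}{a_j-a_l}\; ,\qquad\beta_j=\sum_{l\ne j}\frac{\eps_l}{b_j-b_l}\; ,\qquad \Lambda_j=\eps_j\begin{pmatrix}-1&2\beta_j\\-2\alpha_j&1\end{pmatrix}. \]

\begin{lemma}\label{sew}
There is a unique pair of holomorphic maps $s^\pm:\Sigma^\pm\to\bfC^2$ with $s^+(p)=e_1$, $s^-(q)=e_2$, and $s^+=\eps_js^-/(z-a_j)$ on the $j$th seam. They depend holomorphically on the parameters, and
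\begin{equation}\label{spin}
s^+=e_1+\sum_j\frac{\eps_j\,(e_2+O(\Phi))}{z-a_j}\; ,\qquad s^-=e_2+\sum_j\frac{\eps_j\,(e_1+O(\Phi))}{w-b_j}\; .
\end{equation}
The form $A=\Pi(s^+)dz=-\Pi(s^-)dw$ has no zeros on $\Sigma$, and its only poles are double poles at $p$ and $q$. The monodromy of $dF=AF$ around the $j$th seam, based at $x_j^*$ and counterclockwise in $z$, is
\begin{equation}\label{mono}
P_j=I+2\pi i\Lambda_j+|\eps_j|\,O(\Phi^2+|\eps_j|)\; .
\end{equation}
\end{lemma}

\begin{proof}
Let $R_j^\pm$ be the part of the Laurent series of $s^\pm$ on the $j$th seam with nonnegative powers. By Cauchy's formula, the conditions are equivalent to
\[ s^+(z)=e_1+\sum_l\frac{\eps_l}{z-a_l}\,R_l^-\Big(b_l+\frac{\eps_l^2}{z-a_l}\Big) \]
and the symmetric formula for $s^-$, where $R_j^\pm$ is the same expression without its $j$th term. This is a linear fixed point equation for the $R_j^\pm$ on the removed discs. The operator has sup norm $O(\Phi)$, and it is holomorphic in the parameters once the discs are rescaled to the unit disc. So there is a unique solution, and on the discs
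\[ R_j^+=e_1+\alpha_je_2+O(\Phi^2)\; ,\qquad R_j^-=e_2+\beta_je_1+O(\Phi^2)\; . \]
This gives (\ref{spin}). In particular, $s_1^+$ and $s_2^-$ are $1+O(\Phi)$, so $A$ has no zeros.

On the seam, $s^+=R_j^+(z)+\eps_jR_j^-(w)/(z-a_j)$. The two square terms in $A$ are $\Pi(R_j^+)dz$ and $-\Pi(R_j^-)dw$, and they integrate to zero. The cross term gives $\oint A=2\pi i\Lambda_j+|\eps_j|O(\Phi^2)$. Finally, $\oint|A|=O(|\eps_j|)$, so the higher iterated integrals in $P_j$ are $O(|\eps_j|^2)$.
\end{proof}

Put $\varrho=-\Res_pA_{22}=\Res_qA_{22}$. Then
\begin{equation}\label{res}
\mu^2=1+4\varrho\; ,\qquad \varrho=\sum_j\eps_j(1+O(\Phi))\; .
\end{equation}
For a point $Y_j\in\bfH^3$, the failure of the solution with $X(x_j^*)=Y_j$ to close around the $j$th seam is
\begin{equation}\label{defect}
D_j=P_jY_jP_j^*-Y_j=2\pi i(\Lambda_jY_j-Y_j\Lambda_j^*)+|\eps_j|\,O(\Phi^2+|\eps_j|)\; ,
\end{equation}
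where the estimate is uniform for bounded $Y_j$.

Choose arcs from $x_1^*$ to $x_j^*$ in $\Sigma^+$ and in $\Sigma^-$. Let $T_j^\pm$ be the transport matrices of $dF=AF$ along them. The period problem is to find parameters and points $Y_j$ with
\begin{equation}\label{period}
D_j=0\quad(1\le j\le n)\; ,\qquad T_j^\pm Y_1T_j^{\pm*}=Y_j\quad(2\le j\le n)\; .
\end{equation}
These equations say exactly that $X$ is single valued on $\Sigma\setminus\{p,q\}$. By Lemma \ref{ends}, each solution is a catenoid cousin. The next lemma shows that no surfaces are missed.

\begin{lemma}\label{all}
For large $k$, the surfaces of Proposition \ref{necks} are of the form in Lemma \ref{sew}, with $\Phi\to0$, $\eps_j\to0$ and $\Im\eps_j=o(|\eps_j|)$. The $j$th seam approaches the waist of the catenoid $C_j$, whose radius is $(2+o(1))|\eps_j|$.
\end{lemma}

\begin{proof}
We use Koebe's retrosection theorem \cite{M}: a compact Riemann surface of genus $g$ has a Schottky uniformization in which any given $g$ disjoint simple loops with connected complement lift to loops. Apply it to the core curves of $C_2,\dots,C_n$. We obtain injective coordinates $z$ on $\Omega^+\cup\bigcup C_j$ and $w$ on $\Omega^-\cup\bigcup C_j$, related on each $C_j$ by a Möbius map. Normalize them by $z(p)=\infty$ and $w(q)=\infty$.

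Let $a_j$ be the $z$-coordinate of the lift of $q$ that lies just beyond $C_j$, and define $b_j$ symmetrically. The Möbius relation on $C_j$ is then $(z-a_j)(w-b_j)=t_j$ for some $t_j\ne0$. The annulus $z(C_j)$ separates $a_j$ from $\infty$ and from the other $a_l$.

Use $G$ as a coordinate on compact parts of $C_j$. There
\[ A_{12}=\rho_j(1+o(1))\,dG\; ,\qquad A_{21}=\rho_j(1+o(1))\,d(1/G)\; , \]
with $\rho_j$ real and $\rho_j\to0$. The function $z-a_j$ is univalent and omits $0$ and $\infty$ on annuli exhausting $\bfC\setminus\{0\}$. By normality, $(z-a_j)/\lambda_j\to G$ for suitable constants $\lambda_j$.

Consider $\varphi=A_{12}/dz$ on the half of $\Sigma$ that contains $p$ and is bounded by the curves $|G|=1$ in the necks. It is holomorphic and nowhere zero, including at $p$. On the $j$th boundary curve it equals $(\rho_j/\lambda_j)(1+o(1))$. So $\log\varphi$ is single valued and maps each boundary curve into a disc of radius $o(1)$. By the argument principle, the whole image lies in these $n$ discs. The image is connected, so its diameter is $o(1)$.

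Scale $z$ so that $\varphi(p)=1$. Then $z-a_j=\rho_jG(1+o(1))$ on compact parts of the neck. Likewise, scale $w$ so that $\varphi'=A_{21}/dw$ equals 1 at $q$. Then $w-b_j=\rho_jG^{-1}(1+o(1))$. Hence $t_j=\rho_j^2(1+o(1))$, and the separation property gives $|a_j-a_l|/|\rho_j|\to\infty$ and $|b_j-b_l|/|\rho_j|\to\infty$.

Put $s^+=\sqrt\varphi\,(1,1/G)$ and $s^-=\sqrt{\varphi'}\,(G,1)$. These satisfy the conditions of Lemma \ref{sew}, where $\eps_j$ is the square root of $t_j$ that is close to $\rho_j$.
\end{proof}

\section{Error Estimates}

We continue with the sequence $M_k$. Put $Y_j=X(x_j^*)$, so that $Y_j\to I$, and put $W_j=(Y_j)_{12}$. After a translation along the axis that tends to the identity, chosen by the intermediate value theorem, we may assume $(Y_1)_{11}=(Y_1)_{22}$. After translating $z$ and $w$, we may assume $a_1=\bar b_1=W_1$. We determine the remaining parameters as follows:
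\begin{itemize}
\item We compare $a_j$, $b_j$ and $W_j$ by integrating along each sheet.
\item We derive a balancing equation from $D_j=0$.
\item We compare heights to show that the necks near the most strongly interacting pair have equal sizes.
\item We use the balancing equation to show that these are all the necks.
\end{itemize}

\begin{proposition}\label{apriori}
There is a vortex crystal $v$ such that, along a subsequence,
\[ \frac{\eps_j}{\tau}\to1\; ,\qquad \frac{a_j}{\sqrt\tau},\ \frac{\bar b_j}{\sqrt\tau},\ \frac{W_j}{\sqrt\tau}\to v_j\; ,\qquad \frac{(Y_j)_{11}-(Y_j)_{22}}{\tau|\log\tau|}\to0\; . \]
\end{proposition}

\begin{proof}
{\em Step 1: Positions.} Let $S=\sum_m|\eps_m|/|z-a_m|$. On $\Sigma^+$ we have $S\le n$ and $A=(E_{12}+O(S))dz$. We integrate along line segments, making detours along the seams where necessary. On such a path of length $O(\ell)$,
\begin{equation}\label{path}
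\int\frac{|\eps_m|\,|dz|}{|z-a_m|}=O\Big(|\eps_m|\log\big(2+\ell/|\eps_m|\big)\Big)\; .
\end{equation}
In particular, $X(a_j+z)\to(z,1)$ locally uniformly away from the limits of the $a_l-a_j$. If $a_l-a_j$ is bounded, then $Y_l\to I$ forces $a_l-a_j\to0$. If it were unbounded, there would be two disjoint pieces of $\Sigma^+$ and one of $\Sigma^-$, each converging to a horosphere. That would require mass $12\pi$. So $a_l-a_j\to0$, and likewise $b_l-b_j\to0$. It follows that $\eps_j=o(\Phi)$.

Now join $x_j^*$ to $x_l^*$, and let $\ell=|a_j-a_l|$. If $a_m$ is within $10\ell$ of $a_j$, then $|\eps_m|=O(\Phi\ell)$. Otherwise the $m$th term of $S$ is $O(\Phi)$ on the path. So (\ref{path}) gives $\int S|dz|=o(\ell)$. Since $X\to I$ on the path, integrating $dX$ there, and arguing in the same way on $\Sigma^-$, gives
\begin{equation}\label{pos}
W_j-W_l=(1+o(1))(a_j-a_l)=(1+o(1))(\bar b_j-\bar b_l)\; .
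\end{equation}

\smallskip
{\em Step 2: Balancing.} We have
\begin{equation}\label{entry}
(\Lambda_jY_j-Y_j\Lambda_j^*)_{12}=2\eps_j\beta_j(Y_j)_{22}+2\bar\eps_j\bar\alpha_j(Y_j)_{11}-2(\Re\eps_j)W_j\; .
\end{equation}
Since $D_j=0$, (\ref{defect}) gives $W_j=\bar\alpha_j+\beta_j+o(\Phi)$. By (\ref{pos}),
\begin{equation}\label{force}
\bar W_j=\sum_{l\ne j}\frac{2\eps_l}{W_j-W_l}+o(\Phi)\; .
\end{equation}
In particular, every $W_j$ is $O(\Phi)$.

\smallskip
{\em Step 3: Sizes.} Choose $j_0\ne l_0$ maximizing $|\eps_{l_0}|/|W_{j_0}-W_{l_0}|$. Put $e=|\eps_{l_0}|$ and $r=|W_{j_0}-W_{l_0}|$. Then $e/r=(1+o(1))\Phi$ and $r=O(\Phi)$.

Let $J$ be the set of $j$ with $|W_j-W_{l_0}|=O(r)$. We may assume that this distance divided by $r$ tends to infinity for all other $j$. Since $J$ has at least two elements, $\eps_j=O(e)$ for $j\in J$. We may assume that each of these $\eps_j$ is either $o(e)$ or comparable to $e$.

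On $\Sigma^+$ we have $\partial\log X_{22}=(s_1^+s_2^+-(s_2^+)^2Z)\,dz$. Along the path from $x_j^*$ to $x_l^*$, with $j,l\in J$, we have $Z\to0$. So by (\ref{spin}),
\[ d\log X_{22}=2\Re\sum_m\frac{\eps_m\,dz}{z-a_m}+o(S)|dz|\; . \]
Put $\mathcal L=\log(r/e)$, which tends to infinity. We estimate the integral term by term.
\begin{itemize}
\item If $m\notin J$, the $m$th term contributes $O(\Phi r)=O(e)$.
\item If $m\in J$ and $\eps_m=o(e)$, it contributes $o(e\mathcal L)$, by (\ref{path}).
\item If $m\in J$ and $|\eps_m|\asymp e$, then every other $a_{m'}$ with $m'\in J$ is at distance comparable to $r$ from $a_m$. The term contributes $O(e)$ unless $m=j$ or $m=l$. In those cases it contributes $2\mathcal L\Re\eps_j+O(e)$ and $-2\mathcal L\Re\eps_l+O(e)$ respectively.
\end{itemize}
Also $\int S|dz|=O(e\mathcal L)$. Therefore
\begin{equation}\label{height}
\log(Y_l)_{22}-\log(Y_j)_{22}=2\mathcal L\Re(\eps_j-\eps_l)+o(e\mathcal L)\; .
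\end{equation}
The same calculation on $\Sigma^-$ gives the same formula for the $(1,1)$ entries. Add the two formulas and use $(Y_j)_{11}(Y_j)_{22}=1+|W_j|^2$. The left side is $O(\Phi r)=O(e)$. Hence $\eps_j=\eps_{l_0}(1+o(1))$ for all $j\in J$.

\smallskip
{\em Step 4: There is only one cluster.} For $j\in J$, let $u_j$ be $W_j/r$ minus the mean of these numbers over $J$. By Step 3, the $u_j$ converge to distinct points. The terms of (\ref{force}) with $l\notin J$ are independent of $j\in J$ up to $o(\Phi)$. Subtracting the mean of (\ref{force}) over $J$ gives
\[ \frac r\Phi\,\bar u_j=\pm\sum_{l\in J\setminus\{j\}}\frac2{u_j-u_l}+o(1)\; , \]
where $\pm$ is the sign of $\Re\eps_{l_0}$. Multiply by $u_j$ and sum over $J$:
\[ \frac r\Phi\sum_{j\in J}|u_j|^2=\pm|J|(|J|-1)+o(1)\; . \]
So the sign is positive and $r\asymp\Phi$. Every $W_j$ is then $O(r)$, so $J=\{1,\dots,n\}$ and $e\asymp r^2$.

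Now (\ref{res}) gives $\eps_j/\tau\to1$. By (\ref{force}), $W/\sqrt\tau$ converges to a crystal. The remaining assertions follow from (\ref{pos}) and (\ref{height}).
\end{proof}

\section{Solving the Period Problem}

Fix a crystal $v$ and a small $\tau>0$, and put $\lambda=\tau|\log\tau|$. Introduce rescaled parameters by
\[ a_j=\sqrt\tau\,x_j\; ,\quad b_j=\sqrt\tau\,y_j\; ,\quad\eps_j=\tau c_j\; , \]
\[ (Y_j)_{12}=\sqrt\tau\,\zeta_j\; ,\quad(Y_j)_{11}-(Y_j)_{22}=2\lambda\eta_j\; , \]
with the normalization $x_1=\bar y_1=\zeta_1$ and $\eta_1=0$. The pair $(\zeta_j,\eta_j)\in\bfC\times\bfR$ determines $Y_j$. We work in a small fixed neighborhood of
\[ (x,y,c,\zeta,\eta)=(v,\bar v,1,v,0)\; . \]
By Proposition \ref{apriori}, every sequence of catenoid cousins with $\mu\to1$ has a subsequence whose parameters converge to such a point.

Fix arcs from $v_1$ to the other $v_j$, disjoint except at $v_1$. Use small deformations of them, scaled by $\sqrt\tau$, to define $T_j^+$. Use their complex conjugates to define $T_j^-$.

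Along these arcs,
\[ \int|A|=O(\sqrt\tau)\; ,\qquad\int S|dz|=O(\lambda)\; ,\qquad\int S^2|dz|=O(\tau)\; , \]
\[ \int\sum_m\frac{\eps_m\,dz}{z-a_m}=\frac\lambda2(c_1-c_j)+O(\tau)\; . \]
So (\ref{spin}) gives
\begin{equation}\label{transport}
\begin{aligned}
T_j^+&=I+\sqrt\tau\,(x_j-x_1)E_{12}+\tfrac12\lambda(c_j-c_1)E_0+O(\tau)\; ,\\
T_j^-&=I+\sqrt\tau\,(y_j-y_1)E_{21}-\tfrac12\lambda(c_j-c_1)E_0+O(\tau)\; .
\end{aligned}
\end{equation}
The matrices $T_j^\pm$ and $P_j$ and the number $\varrho$ are holomorphic in $(x,y,c)$. By Cauchy's inequalities, the remainder estimates in (\ref{mono}), (\ref{res}) and (\ref{transport}) also hold for first derivatives on a slightly smaller neighborhood.

We first solve all of the period problem except $(D_j)_{12}=0$.

\begin{lemma}\label{reduce}
For small $\tau$ and $\zeta$ near $v$, the equations
\begin{equation}\label{partial}
T_j^\pm Y_1T_j^{\pm*}=Y_j\; ,\qquad(D_j)_{11}=(D_j)_{22}\; ,\qquad\Re\varrho=n\tau
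\end{equation}
have a unique solution $(x,y,c,\eta)$ near $(v,\bar v,1,0)$. It satisfies $y=\bar x$, $c=\bar c$, $\eta=0$ and $\varrho=n\tau$. As $\tau\to0$, it converges in $C^1$ to $(\zeta,\bar\zeta,1,0)$, and
\[ \mathcal F_\tau(\zeta)_j:=\frac{(D_j)_{12}}{4\pi i\,\tau^{3/2}}\ \longrightarrow\ \sum_{l\ne j}\frac2{\bar\zeta_j-\bar\zeta_l}-\zeta_j=-\frac{\partial\mathcal E}{\partial\bar\zeta_j} \]
in $C^1$.
\end{lemma}

\begin{proof}
Write the first equation of (\ref{partial}) in the coordinates $(\zeta,\eta)$. Divide the second by $8\pi\tau$ and the third by $\tau$. By (\ref{res}), (\ref{defect}) and (\ref{transport}), the system converges in $C^1$ to
\[ x_j=\zeta_j\; ,\quad\bar y_j=\zeta_j\; ,\quad\eta_j=\Re(c_j-c_1)\; ,\quad\eta_j=-\Re(c_j-c_1)\qquad(j\ge2)\; , \]
\[ \Im c_j=0\quad(j\ge1)\; ,\qquad\sum_j\Re c_j=n\; . \]
This is an invertible affine system of $7n-5$ real equations in $7n-5$ real unknowns. The inverse function theorem gives existence, uniqueness and $C^1$ convergence. The limit of $\mathcal F_\tau$ follows from (\ref{defect}) and (\ref{entry}).

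Consider the involution
\[ (x,y,c,\zeta,\eta)\mapsto(\bar y,\bar x,\bar c,\zeta,-\eta)\; . \]
By uniqueness in Lemma \ref{sew}, it replaces $s^+(z)$ by $\sigma\overline{s^-(\bar z)}$, and it acts on $s^-$ symmetrically. So it replaces $T_j^\pm$, $P_j$, $Y_j$ and $\varrho$ by $\sigma\overline{T_j^\mp}\sigma$, $\sigma\bar P_j\sigma$, $\sigma\bar Y_j\sigma$ and $\bar\varrho$. It therefore preserves (\ref{partial}), and it fixes the unique solution.
\end{proof}

Since $Y_j$ and $Y_j+D_j$ both lie in $\bfH^3$, the period problem (\ref{period}) is now equivalent to $\mathcal F_\tau(\zeta)=0$. Rotation about the axis removes one real unknown, so we need one relation among these equations. It comes from the fact that $\mu$ is automatically real.

\begin{lemma}\label{torque}
Let $\tau$ be small and let $\zeta$ be near $v$. If $\mathcal F_\tau(\zeta)=i\psi v$ with $\psi\in\bfR$, then $\psi=0$.
\end{lemma}

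\begin{proof}
Here $o(1)$ refers to $\tau\to0$ and $\zeta\to v$. Put $\hat v_j=v_jE_{12}+\bar v_jE_{21}$. Let $F_1=Y_1^{1/2}$ and $F_j=T_j^+F_1$, so that $F_jF_j^*=Y_j$. Write
\[ U_j=F_j^{-1}P_jF_j=\exp(\Theta_j+H_j)\; , \]
with $\Theta_j$ skew-Hermitian and $H_j$ Hermitian, both traceless and $O(\tau)$.

We have $F_j=I+\sqrt\tau\,\big(\frac12\hat v_1+(v_j-v_1)E_{12}+o(1)\big)$. By (\ref{crystal}), $2\bar\alpha_j$ and $2\beta_j$ both equal $\sqrt\tau\,(v_j+o(1))$. So (\ref{mono}) gives
\begin{equation}\label{skew}
\Theta_j=2\pi i\,\tau c_j\big(-E_0+\sqrt\tau\,(\hat v_1-\hat v_j+o(1))\big)\; .
\end{equation}

By hypothesis, $(D_j)_{12}=-4\pi\tau^{3/2}\psi v_j$. The diagonal entries of $D_j$ are equal, and $\det(Y_j+D_j)=1$ shows that they are $O(\tau^2|\psi|)$. Comparing
\[ U_jU_j^*=I+F_j^{-1}D_j(F_j^*)^{-1}\qquad\text{with}\qquad U_jU_j^*=I+2H_j+O(\tau|H_j|) \]
gives
\begin{equation}\label{herm}
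H_j=-2\pi\tau^{3/2}\psi\,(\hat v_j+o(1))\; .
\end{equation}

Each $U_j$ has real trace, because $P_j=\sigma\bar P_j\sigma$. The product of the $U_j$ in a suitable order is conjugate to the monodromy at $p$ or its inverse. So its trace is $-2\cos\pi\mu$, which is real because $\varrho=n\tau$.

The imaginary part of the trace of a product of the matrices $\exp(\Theta_j+H_j)$ is real analytic, and it vanishes when all $H_j=0$. Its Taylor series begins with the quadratic term $\Im\tr\big((\sum\Theta_j)(\sum H_j)\big)$. Put $\Theta=\sum\Theta_j$ and $|H|=\max|H_j|$. Applying this expansion to single factors and to the whole product, we get
\[ \Im\tr(\Theta_jH_j)=O(\tau^2|H|)\; ,\qquad\sum_j\Im\tr(\Theta H_j)=O(\tau^2|H|)\; . \]
Hence
\[ \sum_j\Im\tr\Big(\Big(\frac{\Theta}{\sum c_l}-\frac{\Theta_j}{c_j}\Big)H_j\Big)=O(\tau^{7/2}|\psi|)\; . \]
By (\ref{skew}), (\ref{herm}) and $\sum v_j=0$, the left side is $-8\pi^2\tau^3\psi\big(\sum|v_j|^2+o(1)\big)$. So $\psi=0$.
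\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t1}]
Take any sequence with $\mu\to1$. By Lemma \ref{all} and Proposition \ref{apriori}, the parameters of a subsequence solve (\ref{partial}) and converge to $(v,\bar v,1,v,0)$ for some crystal $v$. By Lemma \ref{reduce}, $b_j=\bar a_j$, the $\eps_j$ are real, and $Y_1$ lies on the unit hemisphere.

The map that sends the point $z$ of $\Sigma^+$ to the point $w=\bar z$ of $\Sigma^-$ then extends to an antiholomorphic involution $\iota$ of $\Sigma$. It exchanges $p$ and $q$, its fixed set is the union of the seams, and $\iota^*A=\sigma\bar A\sigma$. The maps $X\circ\iota$ and $\sigma\bar X\sigma$ solve the same equation and agree at $x_1^*$, so they are equal. Thus the surface is symmetric, and its waists are the seams.

Every sequence with $\mu\to1$ has such a subsequence, so $\mu_g$ exists. The three convergence statements are contained in Proposition \ref{necks}, Lemma \ref{all} and Proposition \ref{apriori}.
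\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The Hessian of $\mathcal E$ at $v$ has kernel $\bfR\,iv$ and range $(iv)^\perp$. Consider the map
\[ (\zeta,\psi)\mapsto\mathcal F_\tau(\zeta)-i\psi v\; ,\qquad\zeta\in(iv)^\perp,\ \psi\in\bfR\; . \]
Its $C^1$ limit as $\tau\to0$ vanishes at $(v,0)$ and has invertible derivative there. So for small $\tau$ it has exactly one zero near $(v,0)$, and this zero tends to $(v,0)$. By Lemma \ref{torque}, $\psi=0$ at this zero. We obtain a catenoid cousin with exponent $\mu$ whose neck configuration tends to $v$.

For uniqueness, take $\delta$ so small that every crystal within $2\delta$ of $v$ is a rotation of $v$. Consider any sequence of catenoid cousins with $\mu\to1$ whose neck configurations are within $\delta$ of $v$. By Proposition \ref{apriori}, after rotations their parameters converge to $(v,\bar v,1,v,0)$. A further small rotation, chosen by continuity, makes $\zeta\perp iv$. It preserves $\eta_1=0$, because the whole first seam lies on the mirror. For large $k$ these parameters must be the solution just constructed.

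Finally, consider the symmetries of this surface for small $\tau$. They preserve the axis, and none translates along it, since the curvature concentrates at $o$. So the symmetry group is $\bfZ_2\times\Gamma$ with $\Gamma\subset O(2)$. Each element of $\Gamma$ permutes the necks, so it is close to an element of the finite group $\Sym(v)$. This defines a homomorphism $\Gamma\to\Sym(v)$. It is injective because $O(2)$ has no small subgroups. It is surjective because, by the uniqueness argument, the image of the surface under an element of $\Sym(v)$ is a small rotation of the surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{t1}, for $\mu$ close to 1 every neck configuration is within $\delta$ of a crystal. By Theorem \ref{t2}, each equivalence class of crystals accounts for exactly one surface. Congruent surfaces have equivalent neck configurations up to $O(\sqrt\tau)$, so inequivalent crystals give noncongruent surfaces. Lemma \ref{examples} gives the counts in genus 1 and genus 2.
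\end{proof}

\end{document}
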